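\documentclass[11pt,reqno]{amsart}

\usepackage{amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{coro}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{exa}[equation]{Example}

\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}

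\title[Acyclicity and measure preserving transformations]{Acyclicity, measure preserving transformations, and finite stabilizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
De la Harpe and McDuff proved in 1983 that the automorphism group of a nonatomic Lebesgue space of infinite measure is acyclic. We prove that the same is true in finite measure: the group of all measure preserving transformations of $[0,1]$, regarded as a discrete group, has no integral homology in positive degrees. We show that its bounded cohomology vanishes too. Both results also hold for the group of homeomorphisms of the Cantor set preserving a good measure, provided that the measures of the clopen sets generate a divisible group. They are obtained from a vanishing theorem for infinite iterated wreath products of finite symmetric groups, which says that stabilizing each level by a sufficiently divisible finite set induces the zero map on homology in any prescribed finite range of positive degrees.
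\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be Lebesgue measure on $[0,1]$ and $\Aut([0,1],\mu)$ the group of invertible measure preserving transformations, identified when they agree almost everywhere. All groups in this article are given the discrete topology. A group is \emph{acyclic} if its integral homology vanishes in positive degrees. De la Harpe and McDuff showed in \cite{hm} that many large automorphism groups are acyclic. Among them are the permutation group of an infinite set, the unitary group of an infinite dimensional Hilbert space, and the group of measure preserving transformations of $\R$. Results of the same kind for bounded cohomology were obtained by Matsumoto and Morita \cite{mm}, by Fournier-Facio, L\"oh and Moraschini \cite{flm}, and by Fournier-Facio, Monod and Nariman \cite{fmn}.

The proofs in \cite{hm}, like those of Mather \cite{mather} and Wagoner \cite{wag}, use that the object acted upon contains infinitely many disjoint copies of itself. A probability space does not. Fathi proved in \cite{fathi} that $\Aut([0,1],\mu)$ is simple, so that its first homology group is zero. To our knowledge, the question of its acyclicity has remained open, even in degree two. We prove in Theorem \ref{thm:main} that
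\begin{equation}\label{intro:main}
H_n(\Aut([0,1],\mu),\Z)=0\qquad (n\ge 1).
\end{equation}
In particular every central extension of this group splits. We also show (Theorem \ref{thm:bounded}) that cycles can be filled with linear control on their length, and hence that
\begin{equation}\label{intro:bounded}
H^n_b(\Aut([0,1],\mu),\R)=0\qquad (n\ge 1).
\end{equation}
The same proofs apply to certain groups of measure preserving homeomorphisms of the Cantor set (Example \ref{exa:cantor}).

Our starting point is an argument of Corti\~nas \cite[Proposition 7.1.5]{cor}, modelled on one of Wodzicki \cite{wod}. It shows that the homology of certain small stabilizations, which are tight crossed products by the monoid of partial injections of $\N$, is zero. The argument passes from $\N$ to $\N\times\N$ and has three ingredients: one factor of the product is absorbed by the other; the K\"unneth formula and induction on the degree turn absorption into vanishing; and Morita invariance says that nothing is lost by stabilizing. This scheme is suited to our problem because products, unlike disjoint unions, preserve total mass one. If a profinite group $R$ acts on a space $I$, then the map
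\begin{equation}\label{intro:absorb}
I\times R\to I\times R,\qquad (t,\rho)\mapsto(\rho t,\rho)
\end{equation}
conjugates the action on the second factor to the diagonal action. Thus the first two ingredients are available, at least for profinite groups. The third is not. A given finite set of transformations of $[0,1]$ need not lie in a profinite group, nor leave any factor of the space untouched.

We replace Morita invariance by two results on a small kind of stabilization. Let $M_k$ and $W_k$ $(k\ge 1)$ be finite sets, and consider sequences
\[
(m_1,w_1,m_2,w_2,\dots),\qquad m_k\in M_k,\ \ w_k\in W_k.
\]
Let $T^1$ be the group of those maps which apply to each pair $(m_k,w_k)$ a permutation depending on the earlier coordinates. Let $T^0\subset T^1$ be the subgroup where these permutations involve $m_k$ only. The elements of $T^0$ fix the $w_k$ but may depend on all of them, so there is still no untouched factor. Nevertheless we prove in Theorem \ref{thm:tower} that if each $|W_k|$ is sufficiently divisible, in terms of $n$ and of the sizes of the sets preceding it, then
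\begin{equation}\label{intro:tower}
H_q(T^0,\F)\to H_q(T^1,\F)\ \text{ is zero for } 0<q\le n
\end{equation}
and every field $\F$. The proof uses the coordinate $w_k$ as a one-time pad for the permutations applied at the first $k$ levels. The second result, Proposition \ref{prop:cosets}, allows us to split any homology class of $\Aut([0,1],\mu)$ into classes coming from groups like $T^0$.

Section \ref{sec:prelis} contains a lemma on finite partitions and two lemmas on group homology. In Section \ref{sec:towers} we introduce towers, which give the groups $T^0\subset T^1$ in the generality that the induction requires. The vanishing \eqref{intro:tower} is proved in Section \ref{sec:stab}. In Section \ref{sec:parti} we associate towers to a finite set of measure preserving transformations. Section \ref{sec:main} contains the proofs of \eqref{intro:main} and \eqref{intro:bounded}. There we also compute the finite measure counterpart of the tight homology groups $H_*(\Gamma/\cP,\cP)$ of \cite{cor} (Corollary \ref{coro:tight}).

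\section{Preliminaries}\label{sec:prelis}
\numberwithin{equation}{subsection}

\subsection{Divisible measured algebras}

Let $\fB$ be a Boolean algebra and $\mu$ a finitely additive probability measure on $\fB$ which is positive on nonzero elements. Suppose that $\mu$ takes values in a $\Q$-subspace $V\subset\R$, and that
\begin{equation}\label{eq:cut}
A\in\fB,\ \ \alpha\in V,\ \ 0\le\alpha\le\mu(A)\ \Longrightarrow\ (\exists A'\subset A)\ \ \mu(A')=\alpha.
\end{equation}
We call $(\fB,\mu)$ a \emph{divisible measured algebra} if, in addition, either $\fB$ is countable or $(\fB,\mu)$ is the measure algebra of $[0,1]$. We write $\Aut(\fB,\mu)$ for the group of Boolean automorphisms preserving $\mu$. For the measure algebra of $[0,1]$ we have $V=\R$ and $\Aut(\fB,\mu)=\Aut([0,1],\mu)$.

\begin{exa}\label{exa:cantor}
In the countable case $\fB$ is the algebra of clopen subsets of a Cantor set, $\mu$ is a good measure in the sense of Akin \cite{akin} whose set of clopen values is $V\cap[0,1]$, and $\Aut(\fB,\mu)$ is the group of homeomorphisms preserving $\mu$. For instance, the product of the uniform measures on $\prod_{k\ge 1}\{1,\dots,k\}$ is of this kind, with $V=\Q$.
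\end{exa}

By a \emph{partition} we mean a finite partition of the unit of $\fB$ into nonzero elements, called its \emph{cells}. The next lemma is a familiar fact from the theory of dimension groups; compare \cite{ehs} and the related arguments in \cite{akin} and \cite{kr}.

\begin{lem}\label{lem:colour}
Let $\rho$ be a partition of a divisible measured algebra. Then there are a refinement $\pi$ of $\rho$ and a colouring of the cells of $\pi$ with the following properties.
\begin{enumerate}
\item[i)] Cells of the same colour have the same measure.
\item[ii)] Each cell of $\rho$ contains cells of every colour.
\item[iii)] If two unions of cells of $\rho$ have the same measure, then they contain the same number of cells of each colour.
\end{enumerate}
\end{lem}
\begin{proof}
Let $U\subset V$ be the $\Q$-span of the numbers $\mu(A)$, $A\in\rho$, and let $d=\dim_\Q U$. The inclusion $\iota:U\to\R$ belongs to the open cone
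\[
C=\{\ell\in\Hom_\Q(U,\R):\ell(\mu(A))>0\text{ for all }A\in\rho\}.
\]
Choose a basis of $\Hom_\Q(U,\R)$ which lies in $C$ and has barycentre $\iota$. A small perturbation gives a basis $\ell_1,\dots,\ell_d\in C$ of $\Hom_\Q(U,\Q)$ such that $\iota=\sum_c\alpha_c\ell_c$ with all $\alpha_c>0$. After rescaling we may assume that the numbers $\ell_c(\mu(A))$ are positive integers. Evaluating $\iota$ on the basis of $U$ dual to the $\ell_c$, we see that this basis is $\alpha_1,\dots,\alpha_d$. We have
\[
\mu(A)=\sum_{c=1}^d\ell_c(\mu(A))\,\alpha_c .
\]
By \eqref{eq:cut} we can cut each $A\in\rho$ into pieces, $\ell_c(\mu(A))$ of which have measure $\alpha_c$. Give these pieces the colour $c$. Then i) and ii) are clear, and iii) holds because the $\alpha_c$ are linearly independent over $\Q$.
\end{proof}

\subsection{Absorption}

Fix a field $\F$. From now on, homology is taken with coefficients in $\F$ unless otherwise indicated. We say that a group homomorphism is \emph{$n$-null} if it induces zero on $H_q$ for $0<q\le n$. Thus every homomorphism is $0$-null.

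The following lemma is the group theoretic form of the K\"unneth argument recalled in the introduction. It is well known in the theory of mitotic and binate groups (\cite{bdh}, \cite{berrick}).

\begin{lem}\label{lem:absorb}
Let $n\ge 1$ and let $A'\subset A\subset G$ be groups such that $A'\to A$ is $(n-1)$-null. Suppose that there are a homomorphism $\lambda:A\to G$ whose image commutes with $A$, and an element $U\in G$, such that
\[
U\lambda(a)U^{-1}=a\lambda(a)\qquad(a\in A).
\]
Then $H_n(A')\to H_n(G)$ is zero.
\end{lem}
\begin{proof}
Let $\xi\in H_n(A)$ come from $A'$. By the K\"unneth formula and the hypothesis on $A'\to A$, the diagonal of $A$ sends $\xi$ to $\xi\otimes 1+1\otimes\xi$. Apply the homomorphism $A\times A\to G$, $(a,a')\mapsto a\lambda(a')$. Because inner automorphisms act trivially on homology, we obtain $\lambda_*\xi=\iota_*\xi+\lambda_*\xi$, where $\iota:A\to G$ is the inclusion.
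\end{proof}

\subsection{Splitting a homology class}

Let $EG$ be the contractible simplicial set with $E_qG=G^{q+1}$, and $BG=G\backslash EG$. Each subgroup $K\subset G$ determines a simplicial subset $BK\subset BG$, and $BK\cap BK'=B(K\cap K')$. Given subgroups $K_0,\dots,K_n$ and a nonempty set $J\subset\{0,\dots,n\}$, we write $K_J=\bigcap_{j\in J}K_j$. The next lemma is a variant of the usual coset nerve argument (cf. \cite{ah}).

\begin{lem}\label{lem:split}
Let $H\subset G$ be groups, $n\ge 1$ and $\xi\in H_n(H)$. There is a finite set $F\subset H$, containing $1$, with the following property. Let
\[
K^0_j\subset K_j^1\subset\dots\subset K_j^n\subset G\qquad(0\le j\le n)
\]
be subgroups such that
\begin{enumerate}
\item[i)] $g_0K^0_0\cap\dots\cap g_nK^0_n\ne\emptyset$ for all $g_0,\dots,g_n\in F$;
\item[ii)] $K_J^{i-1}\to K_J^{i}$ is $(n-1)$-null for all $J\neq\emptyset$ and $1\le i\le n$.
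\end{enumerate}
Then the image of $\xi$ in $H_n(G)$ lies in the image of $\bigoplus_jH_n(K_j^n)$.
\end{lem}
\begin{proof}
The join $E=H*\dots*H$ of $n+1$ copies of $H$ is an $(n-1)$-connected simplicial complex on which $H$ acts freely. Hence $H_n(H\backslash E)\to H_n(H)$ is onto. It follows that there is a finite set $F\ni 1$ such that $\xi$ comes from $H\backslash Z$, where $Z=H\cdot(F*\dots*F)$.

Now let the $K^i_j$ be given, and put $Y^i=\bigcup_jBK_j^i\subset BG$. A simplex of $Z$ is a family $\sigma=(hg_j)_{j\in J}$ with $h\in H$ and $g_j\in F$. By i) we can choose
\[
f(\sigma)\in\bigcap_{j\in J}hg_jK_j^0,
\]
and we can do so equivariantly, since $H$ permutes the simplices freely. If $\sigma_0\subset\dots\subset\sigma_q$, then $f(\sigma_0),\dots,f(\sigma_q)$ all lie in the coset determined by any one vertex of $\sigma_0$. Thus $f$ defines an $H$-equivariant simplicial map from the barycentric subdivision of $Z$ to $EG$, and the induced map $H\backslash Z\to BG$ takes values in $Y^0$. Any two equivariant maps from a free $H$-complex to $EG$ are equivariantly homotopic. Therefore the image of $\xi$ in $H_n(G)$ comes from $H_n(Y^0)$.

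Next consider the Mayer--Vietoris spectral sequence
\[
E^1_{p,q}=\bigoplus_{|J|=p+1}H_q(K^i_J)\Rightarrow H_{p+q}(Y^i),
\]
which is natural in $i$. It gives a filtration $\Phi^i_0\subset\dots\subset \Phi^i_n=H_n(Y^i)$ with $\Phi^i_p/\Phi^i_{p-1}=E^\infty_{p,n-p}$, where $\Phi_0^i$ is the image of $\bigoplus_jH_n(K_j^i)$. The row $q=0$ is the chain complex of a simplex, so $E^2_{n,0}=0$. For $0<p<n$, the map $Y^{i-1}\to Y^i$ induces zero on $E^1_{p,n-p}$, by ii). Hence it sends $\Phi_p^{i-1}$ into $\Phi_{p-1}^i$ for all $1\le p\le n$. After $n$ steps $H_n(Y^0)$ lands in $\Phi_0^n$.
\end{proof}

\section{Towers}\label{sec:towers}
\numberwithin{equation}{section}

We need the groups of the introduction with two additions. There will be several stabilizing sets at each level, and there will be labels, which are never moved and on which the other sets may depend.

\begin{defi}\label{defi:tower}
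Let $r\ge 1$. An \emph{$r$-tower} is the set of all sequences $x=(x_1,x_2,\dots)$ with
\[
x_k=(b_k,m_k,w_k^1,\dots,w_k^r),\qquad b_k\in B_k,\ \ m_k\in M_k,\ \ w_k^i\in W_k^i.
\]
Here $B_k$ is a nonempty set which may depend on $b_1,\dots,b_{k-1}$, while $M_k$ and the $W_k^i$ are nonempty finite sets which may depend on $b_1,\dots,b_k$. We call $b_k$ the \emph{label}, $M_k$ the \emph{moving set} and $W_k^1,\dots,W_k^r$ the \emph{windows} of level $k$.

For $0\le i\le r$, let $T^i$ be the group of those maps of the tower to itself which, for every $k$, fix $b_k,w_k^{i+1},\dots,w_k^r$ and apply to $(m_k,w_k^1,\dots,w_k^i)$ a permutation depending only on $x_1,\dots,x_{k-1}$ and $b_k$. We call
\[
T^0\subset T^1\subset\dots\subset T^r
\]
the \emph{groups of the tower}.
\end{defi}

Thus $T^r$ consists of all maps which fix the labels and induce, for every $k$, a permutation of the set of truncated sequences $(x_1,\dots,x_k)$.

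Let $\phi:\N\to\N$ be a nondecreasing function on the positive integers. We say that a tower is \emph{$\phi$-large} if the following holds for every choice of labels and all $k$ and $i$. If $s$ is the product of the cardinalities of the sets which precede $W_k^i$ in the list
\[
M_1,W_1^1,\dots,W_1^r,M_2,W_2^1,\dots,W_2^r,\dots
\]
then $|W_k^i|$ is divisible by every positive integer $\le\phi(s)$. The sets of labels do not count towards $s$.

\begin{lem}\label{lem:towers}
Let $\phi$ be nondecreasing and $r\ge 1$.
\begin{enumerate}
\item[i)] If $T^0\subset\dots\subset T^r$ are the groups of a $\phi$-large $r$-tower and $1\le i\le r$, then $T^{i-1}\subset T^i$ are the groups of a $\phi$-large $1$-tower.
\item[ii)] Given a nonempty family of $\phi$-large $r$-towers with groups $T^i_\nu$, the products $\prod_\nu T^i_\nu$ are the groups of a $\phi$-large $r$-tower.
\item[iii)] There is a nondecreasing function $\phi'$ such that the two groups of any $\phi'$-large $1$-tower are the groups $T^0\subset T^r$ of some $\phi$-large $r$-tower.
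\end{enumerate}
\end{lem}
\begin{proof}
For i), take $M_k\times W_k^1\times\dots\times W_k^{i-1}$ as the moving set and $W_k^i$ as the window of level $k$, and make $w_k^{i+1},\dots,w_k^r$ part of the label of level $k+1$. This can only decrease the numbers $s$. For ii), take the disjoint union of the towers and make $\nu$ part of the first label.

For iii), put
\[
t_0(s)=s,\qquad t_i(s)=t_{i-1}(s)\cdot\phi(t_{i-1}(s))!,\qquad \phi'=t_r.
\]
Let $W_k$ be a window of a $\phi'$-large $1$-tower, and $s$ the product of the cardinalities preceding it. Then $t_r(s)/s$ divides $|W_k|$. Hence we can write $W_k=W_k^1\times\dots\times W_k^r$ with $|W_k^i|=t_i(s)/t_{i-1}(s)$ for $i<r$, and with $|W_k^r|$ a multiple of $t_r(s)/t_{r-1}(s)$.
\end{proof}

\section{Homology of finite stabilizations}\label{sec:stab}

\begin{thm}\label{thm:tower}
For each $n\ge 0$ there is a nondecreasing function $\phi_n$ such that, for every $\phi_n$-large $1$-tower, the inclusion $T^0\to T^1$ is $n$-null.
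\end{thm}

The proof is by induction on $n$ and occupies this section. We take $\phi_0=1$. Let $n\ge 1$, assume that $\phi_{n-1}$ has been found, and put
\[
\psi(s)=\max\{\phi_{n-1}(s),(s!)^{n+1}\}.
\]
Fix a $\psi$-large $(n+3)$-tower, and name its windows of level $k$, in order,
\[
P_k,\ Z_k^1,\ \dots,\ Z_k^{n+1},\ E_k.
\]
Write $H=T^0$ and $G=T^{n+3}$. We shall show that
\begin{equation}\label{eq:goal}
H_n(H)\to H_n(G)\ \text{ is zero.}
\end{equation}

We write a point of the tower as $(b,t,y)$, where $b$ is the sequence of labels and
\[
t_k=(p_k,z_k^1,\dots,z_k^{n+1}),\qquad y_k=(m_k,e_k).
\]
Every set, group or map of level $k$ introduced below depends on $b_1,\dots,b_k$ and on no later label. Choices are made separately for each value of $(b_1,\dots,b_k)$. As all our maps fix the labels, we omit them from the notation.

The sequences $(b,t)$ form a $\phi_{n-1}$-large $(n+1)$-tower with moving sets $P_k$ and windows $Z_k^i$. Let
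\[
A^0\subset\dots\subset A^{n+1}
\]
be its groups. We regard them as subgroups of $G$ by setting $a(t,y)=(at,y)$. Unlike $H$, these groups neither move nor depend on the coordinates $e_k$. The next two lemmas serve to transfer homology classes from $H$ to $A^n$.

Let $Q_k$ be the group of those permutations of
\[
M_1\times E_1\times\dots\times M_{k-1}\times E_{k-1}\times M_k
\]
which fix the $e_l$ and apply to each $m_l$ a permutation depending on the preceding coordinates. Put $Q_0=1$. Truncation gives a surjection $Q_k\to Q_{k-1}$; let $N_k$ be its kernel. The group $Q=\varprojlim Q_k$ acts faithfully on the sequences $y$. For a $Q$-valued function $u$ of $t$, write $u_k$ for its component in $Q_k$, and set
\[
\hat u(t,y)=(t,u(t)y).
\]
By Definition \ref{defi:tower} we have
\begin{equation}\label{eq:H}
H=\{\hat u:\ u_k\text{ depends only on }t_1,\dots,t_{k-1}\text{ for every }k\}.
\end{equation}
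If we allow $u_k$ to depend also on $t_k$, we still have $\hat u\in G$.

Call a map of finite sets \emph{uniform} if it is onto and all its fibres have the same cardinality. If $s$ is the product of the cardinalities preceding $P_k$, then $|N_k|\le s!$. Hence $|N_k|^{n+1}$ divides $|P_k|$. So we can recursively choose maps
\[
v_k=(v_k^0,\dots,v_k^n):P_1\times\dots\times P_k\to Q_k^{n+1}
\]
such that, for any fixed $p_1,\dots,p_{k-1}$,
\begin{equation}\label{eq:pad}
\begin{gathered}
p_k\mapsto v_k(p_1,\dots,p_k)\text{ is a uniform map from $P_k$ to the fibre}\\
\text{of }Q_k^{n+1}\to Q_{k-1}^{n+1}\text{ over }v_{k-1}(p_1,\dots,p_{k-1}).
\end{gathered}
\end{equation}
In the limit we obtain $Q$-valued functions $v^0,\dots,v^n$ of $t$. Put
\[
V_j=\widehat{v^j}\in G,\qquad K_j^i=V_jA^iV_j^{-1}\qquad(0\le j\le n,\ \ 0\le i\le n+1).
\]

\begin{lem}\label{lem:pad}
If $g_0,\dots,g_n\in H$, then $g_0K_0^0\cap\dots\cap g_nK_n^0\neq\emptyset$.
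\end{lem}
\begin{proof}
Write $g_j=\widehat{u^j}$ as in \eqref{eq:H}, and put $u_k=(u_k^0,\dots,u_k^n)$. We shall construct $c\in A^0$ such that
\begin{equation}\label{eq:c}
v_k(ct)=u_k(t)v_k(t)\in Q_k^{n+1}\qquad(k\ge 1).
\end{equation}
Suppose that $c$ has been defined on the levels below $k$, so that \eqref{eq:c} holds for $k-1$. Fix $t_1,\dots,t_{k-1}$, and let $p'_1,\dots,p'_{k-1}$ be the $P$-coordinates of its image under $c$. By \eqref{eq:H}, the element $u_k=u_k(t)$ does not depend on $t_k$. Hence, by \eqref{eq:pad}, the maps
\[
p\mapsto u_k\,v_k(p_1,\dots,p_{k-1},p)\qquad\text{and}\qquad p\mapsto v_k(p'_1,\dots,p'_{k-1},p)
\]
are both uniform maps from $P_k$ to a fibre of $Q_k^{n+1}\to Q_{k-1}^{n+1}$. By \eqref{eq:c} for $k-1$, it is the same fibre. Therefore the first map is obtained from the second by precomposing with a permutation of $P_k$. We let $c$ apply this permutation to $p_k$. This defines $c$ on level $k$, and \eqref{eq:c} holds.

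Put $a=c^{-1}\in A^0$. By \eqref{eq:c},
\[
aV_ja^{-1}(t,y)=(t,v^j(ct)y)=g_jV_j(t,y).
\]
Thus $a=g_jV_jaV_j^{-1}\in g_jK_j^0$ for every $j$.
\end{proof}

\begin{lem}\label{lem:inter}
The inclusion $K_J^{i-1}\to K_J^i$ is $(n-1)$-null for every nonempty $J\subset\{0,\dots,n\}$ and $1\le i\le n+1$.
\end{lem}
\begin{proof}
Fix $j_0\in J$, and put $J'=J\setminus\{j_0\}$. Consider the function
\[
\beta=\bigl((v^{j_0})^{-1}v^j\bigr)_{j\in J'}
\]
of $t$, with values in $Q^{J'}$. For $a\in A^i$ we have
\[
V_jaV_j^{-1}(t,y)=(at,\ v^j(at)v^j(t)^{-1}y).
\]
The first coordinate determines $a$. As $Q$ acts faithfully, this map is independent of $j\in J$ if and only if $v^j(at)v^j(t)^{-1}$ is, that is, if and only if $\beta(at)=\beta(t)$ for all $t$. Hence
\[
K_J^i=V_{j_0}C^iV_{j_0}^{-1},\qquad C^i=\{a\in A^i:\beta\circ a=\beta\}.
\]

We claim that $C^0\subset\dots\subset C^{n+1}$ are the groups of a $\phi_{n-1}$-large tower. Let $\beta_k$ be the component of $\beta$ in $Q_k^{J'}$; it is a function of $p_1,\dots,p_k$. By \eqref{eq:pad}, for fixed $p_1,\dots,p_{k-1}$, it is a uniform map from $P_k$ to the fibre of $Q_k^{J'}\to Q_{k-1}^{J'}$ over $\beta_{k-1}$. Let $\bar P_k$ be a set with $|P_k|/|N_k|^{|J'|}$ elements. For each $p_1,\dots,p_{k-1}$, identify every fibre of this uniform map with $\bar P_k$. This replaces the coordinate $p_k$ by a pair $(\beta_k,\bar p_k)$, where the range of $\beta_k$ depends only on $b_1,\dots,b_k$ and $\beta_{k-1}$.

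In the new coordinates, $C^i$ consists exactly of the maps which, for every $k$, fix $b_k$, $\beta_k$ and the $z_k^l$ with $l>i$, and apply to $(\bar p_k,z_k^1,\dots,z_k^i)$ a permutation depending on $b_k$, $\beta_k$ and the lower levels. So the $C^i$ are the groups of the tower with labels $(b_k,\beta_k)$, moving sets $\bar P_k$ and windows $Z_k^i$. This tower is $\phi_{n-1}$-large, because $|\bar P_k|\le|P_k|$. This proves the claim. The lemma now follows from Lemma \ref{lem:towers} i) and the inductive hypothesis.
\end{proof}

\begin{lem}\label{lem:top}
The map $H_n(A^n)\to H_n(G)$ is zero.
\end{lem}
\begin{proof}
By the case $|J|=1$ of Lemma \ref{lem:inter}, the inclusion $A^n\to A^{n+1}$ is $(n-1)$-null. We construct $\lambda$ and $U$ as in Lemma \ref{lem:absorb}.

Let $R_k$ be the group of those permutations of the set of strings $(t_1,\dots,t_k)$ which descend to permutations of all shorter initial strings. Put $R_0=1$ and $R=\varprojlim R_k$. For each choice of labels, an element $a\in A^{n+1}$ acts on the sequences $t$ through an element of $R$, which we also call $a$. Its component in $R_k$ depends only on $b_1,\dots,b_k$.

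If $s$ is the product of the cardinalities preceding $E_k$, then $|R_k|\le s!$. Hence the order of the kernel of the surjection $R_k\to R_{k-1}$ divides $|E_k|$. So there are finite sets $\bar E_k$ and bijections
\[
E_1\times\dots\times E_k\cong R_k\times\bar E_1\times\dots\times\bar E_k\qquad(k\ge 1)
\]
which are compatible with the projections. Use them to write a point of the tower as $(t,m,\rho,\bar e)$, with $\rho\in R$. As in \eqref{intro:absorb}, put
\[
\lambda(a)(t,m,\rho,\bar e)=(t,m,a\rho,\bar e),\qquad U(t,m,\rho,\bar e)=(\rho t,m,\rho,\bar e).
\]
These maps fix the labels and induce permutations of the truncations at every level, so they belong to $G$. The map $\lambda$ is a homomorphism, and its image commutes with $A^{n+1}$. Finally,
\[
U\lambda(a)U^{-1}(t,m,\rho,\bar e)=U(\rho^{-1}t,m,a\rho,\bar e)=(at,m,a\rho,\bar e).
\]
Thus $U\lambda(a)U^{-1}=a\lambda(a)$, and Lemma \ref{lem:absorb} applies.
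\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tower}]
By Lemmas \ref{lem:pad} and \ref{lem:inter}, the subgroups $K_j^i$ satisfy the hypotheses of Lemma \ref{lem:split} for every finite $F\subset H$. Hence the image of $H_n(H)$ in $H_n(G)$ is contained in the sum of the images of the $H_n(K_j^n)$. Each $K_j^n$ is conjugate in $G$ to $A^n$, so \eqref{eq:goal} follows from Lemma \ref{lem:top}. Now let $\psi'$ be the function which Lemma \ref{lem:towers} iii) associates to $\psi$ and $r=n+3$. Then $\phi_n=\max\{\psi',\phi_{n-1}\}$ has the required property.
\end{proof}

\section{Towers of partitions}\label{sec:parti}

In this section $(\fB,\mu)$ is a divisible measured algebra and $G=\Aut(\fB,\mu)$. We fix a finite set $F\subset G$ containing $1$, an integer $r\ge 1$ and a nondecreasing function $\phi$. Let $D_1,D_2,\dots$ be an enumeration of $\fB$ if $\fB$ is countable, and a dense sequence in the measure algebra otherwise.

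We define partitions $\pi_k$ recursively, starting with the trivial partition $\pi_0$. Let $\rho_k$ be the partition generated by $D_k$ and by the partitions $h\pi_{k-1}$ with $h\in F^{-1}F$. Let $\pi_k^0$ be a coloured refinement of $\rho_k$ as in Lemma \ref{lem:colour}. For $1\le i\le r$, let $W_k^i$ be a set with
\begin{equation}\label{eq:windows}
|W_k^i|=\phi(|\pi_k^{i-1}|)!
\end{equation}
elements, and obtain $\pi_k^i$ by cutting each cell of $\pi_k^{i-1}$ into pieces of equal measure indexed by $W_k^i$. This is possible by \eqref{eq:cut}. The pieces inherit the colour of the cell. Finally, put $\pi_k=\pi_k^r$. Thus, as sets,
\[
\pi_k=\pi_k^i\times W_k^{i+1}\times\dots\times W_k^r\qquad(0\le i\le r).
\]
Let $\Sigma_k^i$ be the group of permutations of $\pi_k$ of the form $\sigma\times\mathrm{id}$, where $\sigma$ is a colour preserving permutation of $\pi_k^i$. These permutations preserve the measures of the cells. For $S\subset\N$, put
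\[
G^i(S)=\{g\in G:\ g\text{ permutes }\pi_k\text{ by an element of }\Sigma_k^i\text{ for all }k\in S\}.
\]
We have $G^{i-1}(S)\subset G^i(S)$ and
\begin{equation}\label{eq:inter}
G^i(S)\cap G^i(S')=G^i(S\cup S').
\end{equation}

Let $\fA_k$ be the finite subalgebra generated by $\pi_k$, and $\fA=\bigcup_k\fA_k$. The algebra $\fA$ is invariant under $F$ and $F^{-1}$, and is either equal to $\fB$ or dense in it. Hence every measure preserving automorphism of $\fA$ extends uniquely to an element of $G$.

\begin{prop}\label{prop:istower}
If $S\subset\N$ is infinite, then the chain $G^0(S)\subset\dots\subset G^r(S)$ is isomorphic to the chain of groups of a $\phi$-large $r$-tower.
\end{prop}
\begin{proof}
Let $S=\{k_1<k_2<\cdots\}$ and $k_0=0$. A cell of $\pi_{k_l}$ is determined by the following data:
\begin{enumerate}
\item[a)] the cell $A$ of $\pi_{k_{l-1}}$ which contains it;
\item[b)] its colour $b_l$;
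\item[c)] the position $m_l$ of the cell of $\pi^0_{k_l}$ containing it, in a fixed enumeration of the cells of $\pi^0_{k_l}$ of colour $b_l$ inside $A$;
\item[d)] an element of $W_{k_l}^1\times\dots\times W_{k_l}^r$.
\end{enumerate}
Now $A$ is a union of cells of $\rho_{k_l}$, and its measure is determined by its colour $b_{l-1}$ (it is $1$ if $l=1$). By Lemma \ref{lem:colour}, the number of possible values of $m_l$ is positive and depends only on $b_{l-1}$ and $b_l$. So the cells of $\pi_{k_l}$ are the truncations at level $l$ of the points of an $r$-tower whose labels are the colours. For fixed labels, the product of the cardinalities preceding $W_{k_l}^i$ is at most $|\pi_{k_l}^{i-1}|$. Hence the tower is $\phi$-large, by \eqref{eq:windows}.

An element of the group $T^i$ of this tower is the same as a compatible sequence of permutations $\sigma_l\in\Sigma_{k_l}^i$. Because $S$ is infinite, such a sequence defines a measure preserving automorphism of $\fA$, and therefore comes from a unique element of $G^i(S)$.
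\end{proof}

\begin{prop}\label{prop:cosets}
Let $\N=S_0\sqcup\dots\sqcup S_n$ and $g_0,\dots,g_n\in F$. Then
\[
g_0G^0(S_0)\cap\dots\cap g_nG^0(S_n)\ne\emptyset.
\]
\end{prop}
\begin{proof}
Put $f_0=1$, and $f_k=g_j$ for $k\in S_j$. Regard the elements of $\Sigma_k^0$ as automorphisms of $\fA_k$. We shall choose $\sigma_k\in\Sigma_k^0$ so that each of the measure preserving embeddings
\[
\gamma_k=f_k\sigma_k:\fA_k\to\fA
\]
extends the previous one. Let $\gamma_0$ be the inclusion of $\fA_0$, and suppose that $\gamma_{k-1}$ is given. For $A\in\pi_{k-1}$, put $A'=f_k^{-1}\gamma_{k-1}(A)$. The sets $A'$ are the cells of the partition $f_k^{-1}f_{k-1}\pi_{k-1}$. Thus $A$ and $A'$ are unions of cells of $\rho_k$, and they have the same measure. By Lemma \ref{lem:colour} iii), there is a colour preserving permutation of $\pi_k^0$ which, for every $A$, sends the cells inside $A$ onto the cells inside $A'$. Let $\sigma_k$ be the corresponding element of $\Sigma_k^0$. Then $\gamma_k(A)=f_kA'=\gamma_{k-1}(A)$, as required.

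The $\gamma_k$ define a measure preserving embedding $\gamma:\fA\to\fA$. Its image contains $f_k\fA_k$, and this contains $\fA_{k-1}$ because $\pi_k$ refines $f_k^{-1}\pi_{k-1}$. Hence $\gamma$ is onto, and extends to an element $g\in G$. For $k\in S_j$, the element $g_j^{-1}g$ acts on $\pi_k$ as $\sigma_k$. Thus $g\in g_jG^0(S_j)$ for every $j$.
\end{proof}

\section{The homology of \texorpdfstring{$\Aut(\fB,\mu)$}{Aut(B,mu)}}\label{sec:main}
\numberwithin{equation}{subsection}

Throughout this section $(\fB,\mu)$ is a divisible measured algebra and $G=\Aut(\fB,\mu)$. The main example is $G=\Aut([0,1],\mu)$.

\subsection{Acyclicity}

We treat arbitrary powers of $G$, since the countable power is needed in the next subsection.

\begin{thm}\label{thm:main}
The group $G$ is acyclic. More generally, the direct product $G^\Lambda$ is acyclic for every nonempty set $\Lambda$.
\end{thm}
\begin{proof}
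By the universal coefficient theorem, it is enough to show that $H_n(G^\Lambda,\F)=0$ for every field $\F$ and every $n\ge 1$. Let $\xi\in H_n(G^\Lambda)$, and let $F\subset G^\Lambda$ be the finite set given by Lemma \ref{lem:split}, applied with both groups equal to $G^\Lambda$. For each $\nu\in\Lambda$, carry out the construction of Section \ref{sec:parti} for the $\nu$-th projection of $F$, with $r=n+1$ and with the function $\phi=\phi_n$ of Theorem \ref{thm:tower}. Write $G_\nu^i(S)$ for the resulting groups. Put
\begin{gather*}
S_j=\{k\in\N:k\equiv j \bmod (n+1)\},\\
K_j^i=\prod_{\nu\in\Lambda}G_\nu^i(S_j)\qquad(0\le j\le n,\ \ 0\le i\le n+1).
\end{gather*}
Proposition \ref{prop:cosets}, applied in each factor, shows that condition i) of Lemma \ref{lem:split} holds. By \eqref{eq:inter} we have
\[
K_J^i=\prod_{\nu\in\Lambda}G^i_\nu\Bigl(\bigcup_{j\in J}S_j\Bigr).
\]
By Proposition \ref{prop:istower} and Lemma \ref{lem:towers} ii), for each $J$ these are the groups of a $\phi_n$-large $(n+1)$-tower. Hence, by Lemma \ref{lem:towers} i) and Theorem \ref{thm:tower},
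\begin{equation}\label{eq:null}
K_J^{i-1}\to K_J^i\ \text{ is $n$-null}\qquad(1\le i\le n+1).
\end{equation}
In particular condition ii) of Lemma \ref{lem:split} holds. Therefore $\xi$ is a sum of classes coming from the groups $K_j^n$. By \eqref{eq:null}, each of these classes vanishes in $K_j^{n+1}$. Thus $\xi=0$.
\end{proof}

\begin{coro}\label{coro:central}
Every central extension of $G$ has a unique splitting.
\end{coro}
\begin{proof}
By Theorem \ref{thm:main}, $H^1(G,A)=H^2(G,A)=0$ for every abelian group $A$ with trivial action.
\end{proof}

\subsection{Bounded cohomology}

Let $C_n(G)=\Z[G^n]$ be the bar complex, with faces $d_l$, boundary $\partial$, and the $\ell^1$-norm. The relation between bounded fillings and bounded cohomology used below is due to Matsumoto and Morita \cite{mm}.

\begin{thm}\label{thm:bounded}
There are bounded homomorphisms $h_n:C_n(G)\to C_{n+1}(G)$ such that
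\[
\partial h_n+h_{n-1}\partial=\mathrm{id}\qquad(n\ge 1).
\]
In particular $H^n_b(G,\R)=0$ for all $n\ge 1$.
\end{thm}
\begin{proof}
We first show that for all $n\ge 1$ and $L$ there is an $L'$ such that every $n$-cycle of norm $\le L$ is the boundary of a chain of norm $\le L'$. Otherwise there are $n$-cycles $z_\nu$ $(\nu\in\N)$ of norm $\le L$ whose minimal filling norms tend to infinity. Write
\[
z_\nu=\sum_{i=1}^{N}\epsilon_i\sigma_{i,\nu},\qquad N\le L,\ \ \epsilon_i=\pm1,\ \ \sigma_{i,\nu}\in G^n.
\]
Passing to a subsequence, we may assume that $N$, the signs, and the set of equalities $d_l\sigma_{i,\nu}=d_{l'}\sigma_{i',\nu}$ which hold are all independent of $\nu$. Then $\sum_i\epsilon_i(\sigma_{i,\nu})_\nu$ is a cycle of $G^\N$. By Theorem \ref{thm:main} it is the boundary of some chain $c$. The projections of $c$ are fillings of the $z_\nu$ of norm at most $\|c\|$, a contradiction.

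Now put $h_0=0$ and suppose that $h_{n-1}$ is given. For $\sigma\in G^n$, the chain $\sigma-h_{n-1}\partial\sigma$ is a cycle of norm at most $1+(n+1)\|h_{n-1}\|$. Let $h_n\sigma$ be a filling of it of minimal norm. By the previous paragraph, $h_n$ is bounded. Finally, if $f$ is a bounded real $n$-cocycle, then $fh_{n-1}$ is a bounded cochain whose coboundary is $f$.
\end{proof}

\begin{coro}\label{coro:countable}
Every countable subgroup of $G$ is contained in a countable subgroup of $G$ which is acyclic and has no real bounded cohomology in positive degrees.
\end{coro}
\begin{proof}
Let $\Delta_0$ be the given subgroup. Let $\Delta_{k+1}$ be generated by $\Delta_k$ and by the elements occurring in the chains $h_n\sigma$, for $n\ge 1$ and $\sigma\in\Delta_k^n$. The group $\bigcup_k\Delta_k$ is countable, and its bar complex is preserved by all the $h_n$.
\end{proof}

\subsection{Tight homology}

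Let $\cG$ be the groupoid of germs of the action of $G$ on the Stone space of $\fB$, and let $\cP$ be the ring of locally constant integer valued functions on that space. The Steinberg ring $\Gamma_\mu$ of $\cG$ is the finite measure counterpart of the ring $\Gamma$ of \cite{cor}, with measure preserving partial isomorphisms in place of partial injections of $\N$. The groups
\[
H_*(\Gamma_\mu/\cP,\cP)=\Tor_*^{\Gamma_\mu}(\cP,\cP)
\]
are the groupoid homology groups $H_*(\cG,\Z)$ (see \cite{acm}, \cite{li}).

We use the following result of Li \cite[Theorems A and B]{li}. If a minimal ample groupoid has comparison, and its unit space is compact Hausdorff without isolated points, then there is a connective spectrum $\bK$ whose integral homology is that of the groupoid, and such that the base component $\Omega_0^\infty\bK$ has the homology of the topological full group.

\begin{coro}\label{coro:tight}
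We have $H_0(\Gamma_\mu/\cP,\cP)=V$ and $H_n(\Gamma_\mu/\cP,\cP)=0$ for $n\ge 1$.
\end{coro}
\begin{proof}
Two elements of $\fB$ of the same measure lie in the same $G$-orbit. This is classical for $[0,1]$, and follows from \eqref{eq:cut} by a back and forth argument in the countable case. Together with \eqref{eq:cut}, it shows that $\cG$ is minimal and has comparison, and that integration identifies the coinvariants $H_0(\cG,\Z)=\cP_G$ with $V$. The topological full group of $\cG$ is $G$. By Theorem \ref{thm:main}, the connected infinite loop space $\Omega^\infty_0\bK$ is acyclic, hence weakly contractible. Thus $\bK$ is the Eilenberg--Mac Lane spectrum of $V$. Since $V$ is a $\Q$-vector space, the integral homology of this spectrum is concentrated in degree zero.
\end{proof}

\begin{rem}
The construction of Section \ref{sec:parti} uses that finitely many finite subalgebras of $\fB$ generate a finite subalgebra. The corresponding statement for finite dimensional subalgebras of a $\mathrm{II}_1$ factor is false, and our argument says nothing about the unitary groups of such factors.
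\end{rem}

\end{document}
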